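\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\me}{\mathrm e}
\newcommand{\cA}{\mathcal A}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\rot}{rot}
\setlist[enumerate]{label=\textup{(\alph*)}}

\title{\textbf{Almost Everywhere Chaos in the Forced van der Pol Equation via Blow-Up of a Folded Limit Cycle}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sinusoidally forced \textit{van der Pol equation} has been known to possess chaotic solutions since the work of Cartwright and Littlewood. The chaotic sets which have been constructed for it are not attractors, however, and it has remained open whether typical solutions can be chaotic. We prove that they can. For a set of parameters of positive Lebesgue measure, almost every solution in the entire phase space has a positive Lyapunov exponent, and its statistics are described by finitely many SRB measures. The proof takes place in a three time-scale regime in which relaxation jumps start from folded limit cycles. We show that the return map converges to a circle map, and compute this map by blowing up the whole fold circle. The result is explicit in terms of the ground state of the Mathieu equation. It allows us to verify the hypotheses of the Wang--Young theory without numerical input, and to locate the forcing amplitude below which the attractor is an invariant torus.
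\end{abstract}

\noindent{\small\textbf{Keywords:} Forced van der Pol equation, three time-scale systems, geometric blow-up, strange attractors, SRB measures}

\noindent{\small\textbf{MSC2020:} 34C26, 34C28, 34E15, 37D45, 37E10}

\section{Introduction}

The standard model for a relaxation oscillator under periodic forcing is the van der Pol equation
\begin{equation}\label{eq:vdp}
\ddot x+\mu(x^2-1)\dot x+x=B\sin(\omega\hat t\,),
\end{equation}
where the dot denotes $\dd/\dd\hat t$, $\mu\gg1$ and $B,\omega>0$. Following the experiments in \cite{vdPvdM}, Cartwright and Littlewood \cite{CL,Littlewood} showed that \eqref{eq:vdp} can have infinitely many periodic solutions together with irregular non-periodic ones. Levinson \cite{Levinson} and Levi \cite{Levi} clarified the mechanism for equations with modified nonlinearities, and an interval map was derived by formal asymptotics in \cite{GNV}. \textit{Geometric singular perturbation theory} later led to a description of the slow flow \cite{GHW}, to invariant tori \cite{SW}, and to Haiduc's construction of hyperbolic horseshoes in \eqref{eq:vdp} itself \cite{Haiduc}.

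A horseshoe attracts a set of measure zero, so these results are compatible with almost every solution being asymptotically periodic. Sustained chaos is seen in simulations, e.g.\ in \cite{PL}, but to our knowledge it has not been proved for \eqref{eq:vdp} at any parameter value. The closest result is due to Guckenheimer, Wechselberger and Young \cite{GWY}. They showed that the theory of \textit{rank one attractors} of Wang and Young \cite{WY01,WY08,WY13} applies to a class of relaxation oscillators with two slow variables, and illustrated this with a numerical study of a variant of \eqref{eq:vdp}. Rank one theory has also been applied to kicked limit cycles \cite{OS} and to a forced Duffing equation \cite{WO}. Another route to strange attractors is to unfold a homoclinic tangency \cite{MV}; see \cite{Caby} for recent H\'enon-like attractors in the R\"ossler system. Attractors found in that way are local, and may coexist with sinks which attract most of the phase space.

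There are two obstacles to a global result for \eqref{eq:vdp}. First, rank one theory requires a limiting one-dimensional map, all of whose critical orbits and cycles are under control. This is usually arranged by making the map strongly expanding, which the rigid form of \eqref{eq:vdp} does not readily allow. Second, its conclusions about almost every initial condition require the Jacobian of the return map to have bounded distortion. With two slow variables, the logarithm of this Jacobian typically varies by an unbounded amount across the section.

\medskip

Our aim is to overcome both obstacles using an idea of Jelbart, Kuehn and Kuntz \cite{JKK}. They observed that a folded limit cycle becomes accessible to the \textit{blow-up method} \cite{KS} if the rotation is slow compared with the fast variable, but fast compared with the drift. In this \textit{semi-oscillatory} situation one blows up the entire fold circle, keeps the angle as a global variable, and obtains a Riccati equation with periodic coefficients; see also \cite{Burke}. The results in \cite{JKK} concern one local passage, and exclude large forcing in the fast equation. We use the idea rather than the results.

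For \eqref{eq:vdp} with $\omega$ a small multiple of $\mu$, the Riccati equation is equivalent to the Mathieu equation and yields an explicit circle map. At the amplitude where this map loses invertibility, an identity shows that it has negative Schwarzian derivative in an exponential coordinate. This takes the place of strong expansion. The Jacobian has bounded distortion because there is only one drift variable. We conclude that almost every solution of \eqref{eq:vdp} is chaotic, for a set of $(\mu,B,\omega)$ of positive measure.

Several other ideas are borrowed. Circle maps attached to saddle-node cycles appear in \cite{NPT,DRV}, and for fast-slow systems in \cite{SST}. Changing coordinates to obtain a negative Schwarzian derivative appears in \cite{GSS}. Monotone upper and lower maps are a standard tool for circle endomorphisms \cite{Boyland}, and two parameters were used to control two critical points in \cite{Ott}.

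\medskip

Section \ref{sec:setting} introduces the scaling and the layer problem, and Section \ref{sec:main} contains the main results. The return map is analysed in Section \ref{sec:return}, and the existence of chaos is proved in Section \ref{sec:chaos}. In Section \ref{sec:app} we apply the same analysis to smaller amplitudes. Section \ref{sec:summary} lists some remaining questions.

\section{Assumptions and Setting}\label{sec:setting}

We replace $(\mu,B,\omega)$ by
\[
\eps=\mu^{-2},\qquad \Omega=\omega/\mu,\qquad q=B\mu/\omega^3,
\]
and write $A=q\Omega^2$, $P=2\pi/\Omega$ and $G(x)=x-x^3/3$. In the fast time $t=\mu\hat t$, equation \eqref{eq:vdp} is equivalent to
\begin{equation}\label{eq:sys}
\begin{aligned}
x'&=G(x)+y-A\cos\Omega t,\\
y'&=-\eps x .
\end{aligned}
\end{equation}
The variables $x$, $\theta=\Omega t$ and $y$ move at rates $1$, $\Omega$ and $\eps$. We always let $\eps\to0$ first.

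\begin{assumption}\label{ass}
$0<\Omega\le1$ and $0<A\le1/100$.
\end{assumption}

Solutions exist for all positive times, since $(\eps x^2+y^2)'$ is bounded above. We denote the flow on $\R/P\Z\times\R^2$ by $\phi_t$. It commutes with the involution
\[
M(t,x,y)=(t+P/2,-x,-y).
\]
The mean of a periodic function is written $\av{\cdot}$. The letter $C$ denotes constants which depend only on an upper bound for $P$. How small $\eps$ has to be may depend on $A$ and $\Omega$.

\subsection{Geometry and Dynamics in the Singular Limit}

For $\eps=0$ we obtain the \textit{layer problem}, a scalar periodic equation with parameter $y\ge-1$. We call its $P$-periodic solutions \textit{cycles}. A cycle $x$ has multiplier $\exp(P\av{1-x^2})$.

\begin{lemma}\label{lem:layer}
There is a $y_*$ with $|y_*-2/3|\le A$ such that the following hold.
\begin{enumerate}
\item There is no negative cycle for $y>y_*$, and exactly one, $x_*$, for $y=y_*$. It satisfies $|x_*+1|<1/5$, and it is the only negative cycle with multiplier one. The period map $\Pi$ for $y=y_*$ has $\beta:=\Pi''(x_*(0))/2>0$.
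\item For $-1\le y<y_*$ there is exactly one cycle $x_y$ below $x_*$. It is hyperbolic and attracts all solutions between $-3$ and $x_*$. Moreover, $x_y\to x_*$ as $y\uparrow y_*$.
\item Let $X(t;\tau)$ be the solution for $y=y_*$ with $X(\tau;\tau)=0$. It is asymptotic to $x_*$ from above as $t\to-\infty$, and exponentially asymptotic to $-x_{-y_*}(t+P/2)$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x'>0$ for $x\le-3$, and $G(-1+r)=-2/3+r^2-r^3/3$. For $y=2/3-A$ the interval $[-3,-1]$ is forward invariant, so it contains a cycle. For $y>2/3+A$ we have $x'>0$ on $x\le0$. If $y\ge2/3-A$, then at an extremum of a negative cycle $\frac23r^2\le2A$, so $|r|<1/5$. By compactness there is a largest value $y_*$ with a negative cycle $x_*$. Its multiplier is one by the implicit function theorem.

The function $G$ is strictly convex on $x<0$. This gives $\beta>0$. It also shows that two negative cycles $x_1<x_2$ with the same $y$ satisfy $\av{G'(x_1)}<0<\av{G'(x_2)}$, because the secant slope of $G$ between them has mean zero. Hence $x_*$ is unique. For $y<y_*$ it is a strict supersolution, so there is a cycle below it. Any such cycle has $\av{G'}<\av{G'(x_*)}=0$. Therefore it is unique, and any other negative cycle is repelling. The remaining statements follow from uniqueness, the symmetry $M$, and the fact that bounded orbits of the monotone period map converge to fixed points.
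\end{proof}

Thus the cycles $x_y$ form an attracting manifold which ends at the folded cycle $x_*$. We set
\[
m(y)=\av{x_y}<0,\qquad m_-=-\av{x_*},\qquad m_+=-m(-y_*),\qquad
\sigma_*=\int_{-y_*}^{y_*}\frac{\dd y}{|m(y)|}.
\]
Since $|m|\le3$, we have $\sigma_*>0.43$. The jump from the folded cycle is described by the functions
\[
\varpi_k(\tau)=\frac1{\beta\,(X(-kP;\tau)-x_*(0))},\qquad
J_-(\tau)=-\int_{-\infty}^\tau\partial_\tau X\,\dd t,\qquad
J_+(\tau)=-\int_\tau^\infty\partial_\tau X\,\dd t .
\]

\begin{lemma}\label{lem:S}
The limit $S(\tau)=P\lim_{k\to\infty}(\varpi_k(\tau)-\varpi_k(0))$ is real analytic, with $S'>0$ and $S(\tau+P)=S(\tau)+P$, and
\begin{equation}\label{eq:ratio}
\lim_{k\to\infty}\frac{X(-kP;\tau)-X(-kP-P;\tau)}{-\partial_\tau X(-kP;\tau)}=\frac P{S'(\tau)} .
\end{equation}
The functions $J_\pm$ are real analytic and $P$-periodic, and $\av{J_\pm}=m_\pm$.
\end{lemma}

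\begin{proof}
This is the usual construction of a Fatou coordinate. In the variable $\varpi=1/(\beta(x-x_*(0)))$, the map $\Pi^{-1}$ is holomorphic on a half-plane $\operatorname{Re}\varpi\ge R$, where
\begin{equation}\label{eq:fatou}
\varpi_{k+1}=\varpi_k+1+O(\varpi_k^{-1}),\qquad \varpi_{k+1}'=(1+O(\varpi_k^{-2}))\,\varpi_k' .
\end{equation}
Hence $\varpi_k\sim k$, and $\varpi_k'$ converges to a non-zero limit, uniformly for complex $\tau$ near any compact real interval. The limit is positive for real $\tau$, because $\partial_\tau X<0$. Together with $\varpi_k(\tau+P)=\varpi_{k+1}(\tau)$, this gives the properties of $S$ and \eqref{eq:ratio}. It also gives $\partial_\tau X=O(t^{-2})$ as $t\to-\infty$, while $\partial_\tau X$ decays exponentially as $t\to\infty$. So $J_\pm$ are analytic. Finally, $X(t+P;\tau+P)=X(t;\tau)$ implies
\[
\int_0^PJ_-\,\dd\tau=-\int_0^P\!\!\int_t^\infty\partial_\tau X\,\dd\tau\,\dd t=-\int_0^Px_*\,\dd t,
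\]
and $J_+$ is treated in the same way.
\end{proof}

We can therefore define the lift $h_{q,\Omega}$ of a degree one map of $\R/2\pi\Z$ by
\begin{equation}\label{eq:h}
h_{q,\Omega}(\Omega S(\tau))=\frac{\Omega}{m_+}\left(\int_0^\tau(J_-+J_+)-m_-S(\tau)\right).
\end{equation}

\subsection{The Mathieu Ground State}

For $q\ge0$ let $\lambda=\lambda(q)$ be the lowest $2\pi$-periodic eigenvalue of
\begin{equation}\label{eq:mathieu}
p''=Up,\qquad U(\theta)=q\cos\theta-\lambda .
\end{equation}
Let $p=p_q$ be its positive, even eigenfunction, normalised by $\av{p^{-2}}=1$.

\begin{lemma}\label{lem:mathieu}
For $q>0$ we have $U(0)>0$ and $p'>0$ on $(0,\pi)$. The number $p_q(0)^2$ decreases strictly from $1$ to $0$ as $q$ increases from $0$ to $\infty$.
\end{lemma}

\begin{proof}
The first statement holds because $U$ decreases on $[0,\pi]$ and $p'(0)=p'(\pi)=0$. The function $v=\partial_q(p'/p)$ vanishes at $0$ and $\pi$ and satisfies $(p^2v)'=p^2(\cos\theta-\lambda'(q))$. For the same reason $v>0$ on $(0,\pi)$. Hence $p(0)^2=\av{(p(0)/p)^2}$ is strictly decreasing. A constant test function gives $\lambda\le0$, so $U\ge q/2$ on $[0,\pi/3]$. It follows that $p(\theta)/p(0)\ge\cosh(\sqrt{q/2}\,\min\{\theta,\pi/3\})$ on $[0,\pi]$, and $p(0)^2\to0$.
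\end{proof}

We define $q_c$ by $p_{q_c}(0)^2=1/3$. A numerical evaluation, which is not used below, gives $q_c\approx0.82$. We also define $h_{q,0}$ by
\begin{equation}\label{eq:h0}
h_{q,0}(S_0(\theta))=\frac{3\theta-S_0(\theta)}2,\qquad S_0(\theta)=\int_0^\theta p_q^{-2}.
\end{equation}

\section{Main Results}\label{sec:main}

An invariant probability measure is an \textit{SRB measure} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds. Our main result is the following.

\begin{thm}\label{thm:main}
For every $\delta>0$ there are an $\Omega_0>0$ and an open set $\mathcal O\subset(q_c-\delta,q_c+\delta)\times(0,\Omega_0)$, which projects onto $(0,\Omega_0)$, with the following property. Let $(q,\Omega)\in\mathcal O$, and consider \eqref{eq:vdp} with
\[
\omega=\Omega\mu,\qquad B=q\Omega^3\mu^2 .
\]
For every sufficiently large real $n$, there is a set of $\mu^2\in[n,n+20/\Omega]$ of positive Lebesgue measure for which the following assertions hold.
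\begin{enumerate}
\item \textup{(Positive exponent).} Lebesgue almost every $z\in\R/P\Z\times\R^2$ satisfies
\[
\limsup_{t\to\infty}\frac1t\log\|D\phi_t(z)\|>0 .
\]
\item \textup{(Statistics).} There are finitely many ergodic SRB measures $\nu_i$ such that, for almost every $z$ and some $i=i(z)$, each weak limit point of $t^{-1}\int_0^t\delta_{\phi_u(z)}\,\dd u$ as $t\to\infty$ is a convex combination of $\nu_i$ and its mirror image $M_*\nu_i$. In particular, time averages of continuous $M$-invariant observables converge to their $\nu_i$-averages.
\item \textup{(No entrainment).} There is no asymptotically stable periodic solution.
\end{enumerate}
\end{thm}

The theorem rests on a description of the return map. Let $\Sigma=\{x=0,\ y>1/2\}$, which is transverse to the flow. For $z\in\Sigma$, let $T(z)$ be the first intersection of the forward orbit of $Mz$ with $\Sigma$. Then $T$ is the return map of the flow modulo $M$, and $T^2$ is the return map of the flow itself. Let $\cA=\R/2\pi\Z\times[-1,1]$.

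\begin{thm}\label{thm:return}
Let Assumption \ref{ass} hold, and write $\mu^2=n+a$ with $a\in[0,20/\Omega]$. For all large real $n$ there are a constant $\Phi_n$ and analytic coordinates $(s,Z)$, independent of $a$, which identify an annulus in $\Sigma$ with $\cA$ and have the following properties.
\begin{enumerate}
\item \textup{(Asymptotics).} As $n\to\infty$,
\[
T(s,Z)-\big(h_{q,\Omega}(s)+Z+\Omega\sigma_*a+\Phi_n,\ 0\big)\longrightarrow0
\]
in $C^3$ with respect to $(s,Z,a)$.
\item \textup{(Absorption).} Almost every solution of \eqref{eq:sys} meets $\cA$ in forward time.
\item \textup{(Semi-oscillatory limit).} For each compact interval $I\subset(0,\infty)$ there is an $\Omega_1>0$ such that $(q,\Omega)\mapsto h_{q,\Omega}$ is continuous in $C^3$ on $I\times[0,\Omega_1]$. Here $h_{q,0}$ is given by \eqref{eq:h0}.
\item \textup{(Bounded distortion).} The ratio $|\det DT(z)|/|\det DT(z')|$ is bounded for $z,z'\in\cA$. The bound is independent of $n$ and $a$, and locally uniform in $(q,\Omega)\in I\times(0,\Omega_1]$.
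\end{enumerate}
\end{thm}

Formula \eqref{eq:h0} has a simple interpretation. A solution which is due to leave the fold at phase $s=S_0(\theta)$ actually jumps at phase $\theta$. During the delay $\theta-s$, the variable $y$ drifts at a speed proportional to $|x|\approx1$. This drift is undone after the jump, where $|x|\approx2$. The phase carried to the next fold is therefore $\theta+(\theta-s)/2$. Its derivative with respect to $s$ is $(3p^2-1)/2$, which first vanishes at $q=q_c$.

\begin{corollary}
The set of $(\mu,B,\omega)$ for which almost every solution of \eqref{eq:vdp} has a positive Lyapunov exponent has positive three-dimensional Lebesgue measure.
\end{corollary}

\begin{proof}
The upper limit in Theorem \ref{thm:main}(a) is a Borel function of $z$ and the parameters, so the set is Borel. Apply Fubini's theorem in the coordinates $(\mu^2,q,\Omega)$.
\end{proof}

\section{Proof of Theorem \ref{thm:return}}\label{sec:return}

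We treat the limit $\eps\to0$ in Sections \ref{sub:passage} and \ref{sub:limit}, by comparing each solution with its own shift by one forcing period. The limit $\Omega\to0$ is treated by blow-up in Sections \ref{sub:blowup}--\ref{sub:K3}. The results are combined in Section \ref{sub:end}.

\subsection{Passage through the Folded Cycle}\label{sub:passage}

Let $Q_0=[-3,0]\times[-1,-1/3]$ and $Q_1=[-3,-1/2]\times\{3/8\}$. We consider a solution of \eqref{eq:sys} which starts in $Q_0\cup Q_1$ at a time $t_0$, and denote by $t_e>t_0$ the next zero of $x$. All estimates are uniform over these solutions, and $\eps$ is small.

\begin{lemma}\label{lem:passage}
\begin{enumerate}
\item We have $x\ge-3$ on $[t_0,t_e]$ and $x\le-1/2$ on $[t_0+15,t_e-3]$. Moreover, $x\le-6/5$ from time $t_0+15$ until $y=1/2$.
\item We have $t_e-t_0\le C/\eps$ and $y(t_e)\ge y_*$, and $y(t_e)\to y_*$ as $\eps\to0$.
\item Given $\delta>0$, there is an $N$ such that for all small $d>0$, and then all small $\eps$, we have $|x-x_*|\le\delta$ from one period before $y=y_*-d$ until time $t_e-N$.
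\end{enumerate}
\end{lemma}

\begin{proof}
Note that $G(-1/2)=-11/24$ and $G(-6/5)=-0.624$. Initially $x'\le-1/20$ as long as $x\ge-6/5$, and $x=-6/5$ is a barrier for $y\le1/2$. After that, $x_*$ is a barrier for $y\le y_*$. For $y\ge y_*$ we have $x'\ge1/6$ on $[-1/2,0]$. This proves (a), and shows that $y'\ge\eps/2$ on $[t_0+15,t_e-3]$.

The layer problem at $y_*+d$ has no negative cycle. Hence, once $y\ge y_*+d$, comparison shows that $x$ reaches $0$ in a time bounded in terms of $d$. This proves (b).

For the lower bound in (c), compare with the layer problem at $y_*-2d$, starting when $y=y_*-2d$. This gives $x\ge x_{y_*-2d}-o(1)$ on the stated interval, and we apply Lemma \ref{lem:layer}(b). If $x\ge x_*+\delta$ at some time, then $y>y_*$, and comparison with $X$ shows that $x$ reaches $0$ within a time depending only on $\delta$ and the layer problem.
\end{proof}

From now on the solution starts in $Q_0$, and $t_1$ is the time at which $y=0$. Set
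\[
D(t)=x(t)-x(t-P),\qquad H(t)=-\int_{t-P}^tx .
\]
Since the forcing has period $P$, on $[t_0+15+P,t_e]$ we have
\begin{equation}\label{eq:DH}
D'=\gamma D+\eps H,\qquad H'=-D,\qquad |\gamma-(1-x^2)|\le3|D|,\qquad 1\le H\le3P .
\end{equation}
Here $\gamma$ is the secant slope of $G$ between $x(t-P)$ and $x(t)$, and the bounds on $H$ follow from Lemma \ref{lem:passage}(a) and $P\ge2\pi$. We also define
\[
\Lambda(t,u)=\exp\int_u^t(1-x^2),\qquad W(t)=\Lambda(t,t_0)+\eps\int_{t_0}^t\Lambda(t,u)\,\dd u ,
\]
so that $W'=(1-x^2)W+\eps$ and $W(t_0)=1$.

\begin{lemma}\label{lem:W}
We have $0<W\le CD$ on $[t_1,t_e]$, and $\sup_{[t_0,t_e]}W+\int_{t_0}^{t_e}W\le C$.
\end{lemma}

\begin{proof}
On $[t_0+15+P,t_1]$ both $\gamma$ and $1-x^2$ lie in $[-8,-2/5]$, and $t_1-t_0\ge1/(9\eps)$. Hence $W\le C(\me^{-2(t-t_0)/5}+\eps)$ on $[t_0,t_1]$, and \eqref{eq:DH} gives $D(t_1)\ge\eps/10$. Since $H>0$, the function $D$ stays positive on $[t_1,t_e]$, and
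\[
\int_{t_1}^{t_e}D=H(t_1)-H(t_e)\le3P .
\]
The quotient $u=W/D$ satisfies $u(t_1)\le C$ and
\[
u'=(1-x^2-\gamma)u+\frac\eps D(1-Hu).
\]
Thus $u'\le3Du$ whenever $u\ge1$, and so $u\le C\me^{9P}$. The claims follow, since $D\le3$.
\end{proof}

\begin{lemma}\label{lem:complex}
There is a $\rho>0$, depending only on an upper bound for $P$, such that $t_e$ and $y_e=y(t_e)$ extend holomorphically to all complex data $(\tilde t_0,\tilde x_0,\tilde y_0,\tilde\eps)$ with
\[
|\tilde t_0-t_0|,\quad|\tilde x_0-x(t_0)|,\quad \eps^{-1}|\tilde y_0-y(t_0)|,\quad|\tilde\eps^{-1}-\eps^{-1}|\ <\ \rho .
\]
The extensions satisfy $|\tilde t_e-t_e|+\eps^{-1}|\tilde y_e-y_e|\le C$. For real data in $Q_0$ we also have $|\log\tilde\Lambda(\tilde t_e,\tilde t_0)-\log\Lambda(t_e,t_0)|\le C$.
\end{lemma}

\begin{proof}
Continue the perturbed solution from $\tilde t_0$ to $t_0$, and then along the real axis. Put $\xi=\tilde x-x=Wz$ and $\eps\eta=\tilde y-y$. Then
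\[
z'=\frac\eps W(\eta-z)-\Big(x+\frac\xi3\Big)Wz^2,\qquad
\eta'=-\frac{\tilde\eps}\eps Wz+(\tilde\eps^{-1}-\eps^{-1})\,\tilde\eps x .
\]
Let $V=\max\{|z|,|\eta|\}$, so that $V(t_0)\le C\rho$. The first term in $z'$ does not increase $|z|$ when $|z|\ge|\eta|$. Hence, while $V\le1$, the upper right derivative of $V$ is at most $CWV+C\rho\eps$. Lemma \ref{lem:W} and Gronwall's inequality give $V\le C\rho$ on $[t_0,t_e]$ if $\rho$ is small.

Since $x'(t_e)\ge1/2$, the implicit function theorem provides a unique zero $\tilde t_e$ of $\tilde x$ near $t_e$, which is holomorphic in the data and obeys the stated bounds. For real data in $Q_0$ it is the first zero, by Lemma \ref{lem:passage}. The last claim follows from $\int|\tilde x^2-x^2|\le C\int W\le C$.
\end{proof}

\subsection{The Limit of the Return Map}\label{sub:limit}

Let $\eps=1/(n+a)$ with $a\in[0,20/\Omega]$. Let $y_n$ be the value of $y_e$ for the solution through $(t,x,y)=(0,-2,-1/2)$ with $a=0$. Then $y_n\to y_*$. On $\Sigma$ we use the crossing time $\tau$ and $Y=n(y-y_n)$ as coordinates.

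A solution which starts in $[-3,0]\times[-1,-1/2]$ visits $[-3,0]\times[-1/2,-1/2+3P\eps]$ at some time in $P\Z$. It can be joined to a translate of the reference solution by a bounded number of applications of Lemma \ref{lem:complex}. Therefore
\begin{equation}\label{eq:trap}
|Y_e|\le C\quad\text{for all solutions starting in }[-3,0]\times[-1,-1/2].
\end{equation}
Write $T(\tau,Y)=(\tau_e,Y_e)$, where $\tau_e=t_e$ is regarded as a real number. By Lemma \ref{lem:S}, the function
\[
\Gamma(\tau)=\int_0^\tau J_--m_-S(\tau)
\]
is $P$-periodic.

\begin{proposition}\label{prop:diff}
As $n\to\infty$, uniformly for $(\tau,Y,a)$ in bounded sets,
\[
S'(\tau_e)\,\dd\tau_e=\frac{\dd Y+J_+(\tau)\,\dd\tau}{m_+}+\sigma_*\,\dd a+o(1),\qquad
\dd Y_e=\Gamma'(\tau_e)\,\dd\tau_e+o(1).
\]
\end{proposition}

\begin{proof}
It suffices to consider a fixed tangent vector $(\dot\tau,\dot Y,\dot a)$, and a sequence along which $(\tau,Y,a)$ and $\tau_e\bmod P$ converge. The solution starts at $t_0=\tau+P/2$ with $x=0$ and $y=-y_n-Y/n$. Its variation $(\xi,\eps\eta)$ satisfies
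\begin{equation}\label{eq:var}
\xi'=(1-x^2)\xi+\eps\eta,\qquad \eta'=-\xi+\eps x\dot a,
\end{equation}
with $\xi(t_0)=-x'(t_0)\dot\tau$ and $\eta(t_0)=-\dot Y+o(1)$. The proof of Lemma \ref{lem:complex} gives $\xi=O(W)$ and $\eta=O(1)$. Set
\[
\zeta_0=\frac{\dot Y+J_+(\tau)\dot\tau}{m_+},\qquad \zeta=\zeta_0+\sigma_*\dot a .
\]
Fix $\delta>0$. Let $d\le\delta$ be small as in Lemma \ref{lem:passage}(c), and let $t_2$ be the time at which $y=y_*-d$.

\textit{Step 1: the attracting cycles.} On $[t_0,t_2]$ the cycles $x_y$ are uniformly hyperbolic. As in classical averaging \cite{PR}, there is a $\kappa>0$ such that, with constants depending on $d$,
\[
\Lambda(t,u)=O(\me^{-\kappa(t-u)})\quad(u\le t),\qquad |x-x_{y(t)}|+W=O(\me^{-\kappa(t-t_0)}+\eps).
\]
The function $b_y=\partial_yx_y$ solves $b'=(1-x_y^2)b+1$. Hence $v=\xi-\eps\eta b_y$ satisfies $v'=(1-x^2)v+O(\eps\me^{-\kappa(t-t_0)}+\eps^2)$. Solving for $v$ and substituting in \eqref{eq:var} gives
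\[
\eta'=-\xi(t_0)\Lambda(t,t_0)+\eps(-b_y\eta+x_y\dot a)+O(\eps\me^{-\kappa(t-t_0)/2}+\eps^2).
\]
The remainder has integral $O(\eps)$. On bounded time intervals $x\to-X(t-P/2;\tau)$, so the first term has integral $-J_+(\tau)\dot\tau+o(1)$ by dominated convergence. We average the second term. For positive slow times $\sigma=\eps(t-t_0)$, the pair $(y,\eta)$ then converges to the solution of
\[
\frac{\dd y}{\dd\sigma}=-m(y),\qquad\frac{\dd\eta}{\dd\sigma}=-m'(y)\eta+m(y)\dot a,\qquad (y,\eta)(0)=(-y_*,-m_+\zeta_0).
\]
This solution has $\eta=m(y)(\zeta_0+\sigma\dot a)$. If $d$ was chosen small enough, it follows that
\[
\eta(t_2)=-m_-\zeta+O(\delta)+o(1).
\]
Here and below the constants in $O(\delta)$ do not depend on $d$ or $\delta$.

\textit{Step 2: the fold.} Translate time by multiples of $P$ so that $t_e$ converges, and denote the limit by $\tau_e$. Let $t_3=-kP$, with $k$ fixed and so large that $|x-x_*|\le\delta$ on $[t_2-P,t_3]$. On $[t_2,t_3]$ we then have $H=Pm_-+O(\delta)$, and so
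\[
\int_{t_2}^{t_3}D=H(t_2)-H(t_3)=O(\delta).
\]
Since $\xi=O(D)$ and $\eps(t_3-t_2)\le2d+o(1)$, we obtain $\eta=-m_-\zeta+O(\delta)+o(1)$ throughout $[t_2,t_3]$. The bounded function $u=\xi/D$ satisfies
\[
u'=\frac{\eps H}D\Big(\frac\eta H-u\Big)+O(D).
\]
We have $t_3-t_2\ge d/(4\eps)$, so the Cauchy--Schwarz inequality gives
\[
\int_{t_2}^{t_3}\frac{\eps H}D\ge\frac{\eps(t_3-t_2)^2}{3P}\longrightarrow\infty .
\]
Variation of constants now yields $u(t_3)=-\zeta/P+O(\delta)+o(1)$.

\textit{Step 3: the jump.} On $[t_3-P,t_e]$ we have $x\to X(\cdot\,;\tau_e)$. Since $\xi(t_3)=u(t_3)D(t_3)$, equations \eqref{eq:ratio} and \eqref{eq:var} show that for large $k$
\[
\xi(t)=\Big(\frac\zeta{S'(\tau_e)}+O(\delta)\Big)\partial_\tau X(t;\tau_e)+o(1),\qquad t\in[t_3,t_e].
\]
At $t=\tau_e$ we have $\partial_\tau X=-\partial_tX$. Therefore
\[
\dot\tau_e=-\frac{\xi(t_e)}{x'(t_e)}=\frac\zeta{S'(\tau_e)}+O(\delta)+o(1).
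\]
Since $y'(t_e)=0$, we have $\dot Y_e=\eta(t_e)+o(1)$. Integrating $\eta'$ over $[t_3,t_e]$, with $k$ large, gives
\[
\dot Y_e=-m_-\zeta+\frac{J_-(\tau_e)}{S'(\tau_e)}\,\zeta+O(\delta)+o(1).
\]
The result follows because $\delta$ is arbitrary.
\end{proof}

\subsection{Blow-up and Local Coordinate Charts}\label{sub:blowup}

It remains to compute $S$ and $J_\pm$ for small $\Omega$. With $x=-1+r$ and $\theta=\Omega t$, the layer problem is
\[
r'=r^2-\tfrac13r^3+(y-\tfrac23)-q\Omega^2\cos\theta,\qquad\theta'=\Omega .
\]
For $\Omega=0$ it has a circle of fold points at $r=0$, $y=2/3$. Following \cite{JKK}, we blow up this circle and leave $\theta$ unchanged:
\[
(r,\,y-\tfrac23,\,\Omega)=(\rho\bar r,\,\rho^2\bar y,\,\rho\bar\Omega),\qquad(\bar r,\bar y,\bar\Omega)\in S^2,\quad\rho\ge0 .
\]
The solutions $X$ emanate from the folded cycle, so no entry chart is needed. In the rescaling chart $K_2$ we have $r=\Omega r_2$ and $y-2/3=\Omega^2y_2$. In the exit chart $K_3$ we use $r$ and $\Omega_3=\Omega/r=1/r_2$, and keep $y_2$ as a parameter. Throughout, $q$ lies in a compact interval $I\subset(0,\infty)$, and $\theta_0=\Omega\tau$ is the angle at which $X=0$.

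\subsection{Dynamics in the Rescaling Chart $K_2$}

In $K_2$ we obtain the regular perturbation problem
\begin{equation}\label{eq:K2}
\frac{\dd r_2}{\dd\theta}=r_2^2+y_2-q\cos\theta-\frac\Omega3r_2^3 .
\end{equation}

\begin{lemma}\label{lem:K2}
In $K_2$ coordinates, the value $y_*$ and the cycle $x_*$ are analytic in $(q,\Omega)$ up to $\Omega=0$, where they equal $y_2=\lambda(q)$ and $r_2=-p'/p$. For $\Omega=0$ and $y_2=\lambda(q)$, the solution which tends to $+\infty$ as $\theta\uparrow\theta_0$ is
\begin{equation}\label{eq:riccati}
r_2(\theta)=-\frac{p'(\theta)}{p(\theta)}+\frac1{p(\theta)^2\,(S_0(\theta_0)-S_0(\theta))},\qquad\theta<\theta_0 .
\end{equation}
For this solution $\varpi_k=k+S_0(\theta_0)/2\pi$.
\end{lemma}

\begin{proof}
For $\Omega=0$ and $y_2=\lambda$, the substitution $r_2=-v'/v$ turns \eqref{eq:K2} into \eqref{eq:mathieu}. The choice $v=p$ gives a cycle with multiplier one, and $v=p\,(S_0(\theta_0)-S_0)$ gives \eqref{eq:riccati}. At this cycle the period map has $\partial_{y_2}\Pi>0$ and $\Pi''>0$. Hence the equations $\Pi(r_2)=r_2$, $\Pi'(r_2)=1$ can be solved for $(r_2,y_2)$ analytically in $(q,\Omega)$. For $\Omega>0$ the resulting cycle is $x_*$, by Lemma \ref{lem:layer}(a).

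The variable $\varpi$ is unchanged by affine rescaling of $x$, so it is defined in $K_2$ for $\Omega=0$ as well. By \eqref{eq:riccati}, $\varpi_k$ is proportional to $S_0(\theta_0)+2\pi k$, and \eqref{eq:fatou} fixes the factor.
\end{proof}

\subsection{Dynamics in the Exit Chart $K_3$}\label{sub:K3}

We follow $X$ backwards from $r=1$, where $\Omega_3=\Omega$, to a section $\Omega_3=E$. With $\Omega_3$ as the independent variable and $r=\Omega/\Omega_3$,
\begin{equation}\label{eq:K3}
\frac{\dd\theta}{\dd\Omega_3}=-\frac1{1-r/3+\Omega_3^2(y_2-q\cos\theta)},\qquad\theta|_{\Omega_3=\Omega}=\theta_0 .
\end{equation}

\begin{proposition}\label{prop:blowup}
There are an $\Omega_1>0$ and a complex neighbourhood of $[0,2\pi]$ on which $S'$, $J_-$ and $J_+$, regarded as functions of $\theta_0$, are holomorphic. They depend continuously on $(q,\Omega)\in I\times[0,\Omega_1]$ in the uniform norm, if for $\Omega=0$ we set
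\[
S'=p^{-2},\qquad J_-=1,\qquad J_+=2 .
\]
\end{proposition}

\begin{proof}
Choose $E<1/2$ so small that the denominator in \eqref{eq:K3} has modulus at least $1/2$ for $|\operatorname{Im}\theta|\le2$ and $\Omega\le\Omega_3\le E$. For $|\operatorname{Im}\theta_0|\le1$ the solution exists up to $\Omega_3=E$, is holomorphic in $\theta_0$, and satisfies $|\theta-\theta_0|\le2\Omega/r$. By Cauchy's estimate,
\begin{equation}\label{eq:dtheta}
\partial_{\theta_0}\theta=1+O(\Omega/r)\qquad\text{for }|\operatorname{Im}\theta_0|\le1/2 .
\end{equation}
Let $\theta_E$ be the value of $\theta$ at $\Omega_3=E$. Since $\int_\Omega^Er\,\dd\Omega_3=O(\Omega\ln\Omega)$, Gronwall's inequality shows that $\theta_E$ converges uniformly as $\Omega\to0$. The limit is the angle at which \eqref{eq:riccati} equals $1/E$.

We continue backwards in $K_2$, first from $\theta_E$ to the real axis and then along it. By Lemma \ref{lem:K2}, the half-plane $\operatorname{Re}\varpi\ge R$ and the constants in \eqref{eq:fatou} can be chosen uniformly in $(q,\Omega)$. Fix $k_0>R+1$. By Lemma \ref{lem:K2} and regular perturbation on a finite interval, $\varpi_{k_0}$ is holomorphic in $\theta_0$ on a fixed neighbourhood of $[0,2\pi]$, continuous in $(q,\Omega)$, and takes values in that half-plane. Hence $\partial_{\theta_0}\varpi_k$ converges uniformly in $(\theta_0,q,\Omega)$. Since $S'=2\pi\lim\partial_{\theta_0}\varpi_k$, the statement about $S'$ follows. We also obtain $\partial_{\theta_0}r_2=O(\theta^{-2})$ uniformly as $\theta\to-\infty$.

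In $K_3$ we have $-\partial_\tau X\,\dd t=\partial_{\theta_0}\theta\,\dd r$, and in $K_2$ we have $-\partial_\tau X\,\dd t=-\Omega\,\partial_{\theta_0}r_2\,\dd\theta$. Thus
\[
J_-=\int_{\Omega/E}^1\partial_{\theta_0}\theta\,\dd r-\Omega\int_{-\infty}^{\theta_E}\partial_{\theta_0}r_2\,\dd\theta .
\]
This is holomorphic in $\theta_0$, continuous for $\Omega>0$, and equal to $1+O(\Omega\ln\Omega)$ by \eqref{eq:dtheta}.

Finally, $J_+=x'(0)\int_0^\infty\exp\big(\int_0^t(1-x^2)\big)\dd t$, where
\[
x'=G(x)+y_*-q\Omega^2\cos(\theta_0+\Omega t),\qquad x(0)=0 .
\]
For $|\operatorname{Im}\theta_0|\le1$ this is a uniformly $O(\Omega^2)$ perturbation of $x'=G(x)+2/3$, whose solution tends to the hyperbolic sink $x=2$. The integral therefore converges uniformly. For $\Omega=0$ we get $J_+=\int_0^\infty x'\,\dd t=2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:return}}\label{sub:end}

\textit{Assertion (a).} Consider the two functions
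\[
S(\tau_e)-\frac1{m_+}\Big(Y+\int_0^\tau J_+\Big)-\sigma_*a,\qquad Y_e-\Gamma(\tau_e)
\]
on a bounded box of $(\tau,Y,a)$. Their differentials tend to zero by Proposition \ref{prop:diff}. Their derivatives of each positive order are bounded, by Lemma \ref{lem:complex}, Cauchy's estimates and the periodicity of $S'$ and $\Gamma$. By interpolation, each differs from its value at $(0,0,0)$ by $o(1)$ in $C^3$. Let $Y_n$ be the value of the second function at that point. It is bounded by \eqref{eq:trap}. In view of \eqref{eq:h}, Assertion (a) holds in the coordinates
\[
s=\Omega S(\tau),\qquad Z=\frac\Omega{m_+}\big(Y-\Gamma(\tau)-Y_n\big).
\]
The convergence holds on every bounded range of $Y$. In particular, for large $n$ the map $T$ sends the band $|Y|\le C$ of \eqref{eq:trap} into $\cA$.

\medskip
\textit{Assertion (b).} Fix the initial time, and consider the closed set of initial conditions for which $|x|\le1/2$ forever. It lies in $|y|\le2$, since otherwise $|x'|\ge1$ for two time units. The period map sends this set into itself and multiplies its area by at least $\me^{3P/4}$. Hence its area is zero. Up to the symmetry $M$, every other solution has $x<-1/2$ at some time.

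We may assume that $y\le1/3$ at such a time. Indeed, suppose that $y>1/3$. Then $y$ increases while $x<0$, and $x'\ge1/20$ on $[-1/4,0]$. If $x$ stayed below $-1/4$, then $y$ and $x'$ would tend to $+\infty$, which is absurd. So $x$ reaches $0$ with $y>1/3$, and shortly afterwards the mirror solution has $x<-1/2$ and $y<0$.

The line $x=-1/2$ is a barrier for $y\le3/8$, so $y$ increases to $3/8$. For $x\le-3$ and $y\ge1/3$ we have $x'\ge2|x|^3/9$, so $y$ gains at most $3\eps/2$ in this region. Consequently the solution passes through $Q_1$. By Lemma \ref{lem:passage} it then meets $\Sigma$ with $y=y_*+o(1)$. The next iterate of $T$ satisfies \eqref{eq:trap}, and all later ones lie in $\cA$. This proves (b).

\medskip
\textit{Assertion (c).} Since $m_\pm=\av{J_\pm}$, this follows from \eqref{eq:h}, Proposition \ref{prop:blowup} and Cauchy's estimates.

\medskip
\textit{Assertion (d).} In the coordinates $(\tau,Y)$, Liouville's formula gives
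\[
|\det DT|=\Lambda(t_e,t_0)\,\frac{|x'(t_0)|}{|x'(t_e)|},
\]
and both speeds lie in $[1/2,1]$. The oscillation of $\Gamma$ is at most $2Pm_-$, so $Y$ varies by at most $C$ on $\cA$. Any two points of $\cA$ are therefore joined by at most $C$ applications of Lemma \ref{lem:complex}. The change to $(s,Z)$ multiplies the determinant by $S'(\tau_e)/S'(\tau)$, which is controlled by Proposition \ref{prop:blowup}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:chaos}

\subsection{Rank One Attractors}

Let $f$ be a $C^2$ circle map with finite non-empty critical set $\mathcal C$. It is a \textit{Misiurewicz map} if there are $\delta_0,\lambda_0,N_0>0$ and $c_0\in(0,1]$ such that the following hold, where $V$ is the $\delta_0$-neighbourhood of $\mathcal C$.
\begin{itemize}
\item[(M1)] $f''\ne0$ on $V$, and the orbits of the critical values stay at distance more than $2\delta_0$ from $\mathcal C$.
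\item[(M2)] Suppose that $s,\dots,f^{j-1}(s)\notin V$. Then $|(f^j)'(s)|\ge\me^{\lambda_0j}$ if $j\ge N_0$, and $|(f^j)'(s)|\ge c_0\me^{\lambda_0j}$ if $f^j(s)\in V$.
\item[(M3)] For each $s\in V\setminus\mathcal C$ there is a $j$, comparable to $|\log\operatorname{dist}(s,\mathcal C)|$, such that $f(s),\dots,f^{j-1}(s)\notin V$ and $|(f^j)'(s)|\ge c_0^{-1}\me^{\lambda_0j/3}$.
\end{itemize}
We use the results of Wang and Young \cite{WY01,WY08,WY13} in the form given in \cite[Sec.~4]{Ott}; see also \cite{OS}.

\begin{thm}[Wang--Young]\label{thm:WY}
Let $T_{\alpha,j}$, for $|\alpha-\alpha_*|\le1$ and $j\in\mathbb N$, be embeddings of $\cA$ into itself which are $C^3$ in $(s,Z,\alpha)$. Assume the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item As $j\to\infty$ they converge, in $C^3$ with respect to $(s,Z,\alpha)$, to a map $(\mathcal F(s,Z,\alpha),0)$.
\item The ratios $|\det DT_{\alpha,j}(z)|/|\det DT_{\alpha,j}(z')|$ are uniformly bounded.
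\item With $f_\alpha=\mathcal F(\cdot,0,\alpha)$, the map $f_{\alpha_*}$ is a Misiurewicz map, and $\partial_Z\mathcal F(c,0,\alpha_*)\ne0$ at each of its critical points $c$.
\item For each such $c$, let $c(\alpha)$ be its continuation, and let $v(\alpha)$ be the continuation of $f_{\alpha_*}(c)$ as a point with fixed itinerary. Then $\frac{\dd}{\dd\alpha}\big(f_\alpha(c(\alpha))-v(\alpha)\big)\ne0$ at $\alpha_*$.
\end{enumerate}
Then for each large $j$ there is a set of $\alpha$ of positive measure for which $T_{\alpha,j}$ has finitely many ergodic SRB measures, and Lebesgue almost every point of $\cA$ has a positive Lyapunov exponent and is generic for one of them.
\end{thm}

In our case $f_\alpha=\alpha+h_{q,\Omega}$. The work that remains is to find parameters which satisfy (iii) and (iv).

\subsection{A Schwarzian Inequality}

For $\ell\ge0$ and a function $h$, define
\[
\mathcal S_\ell h=h'h'''-\tfrac32(h'')^2+\ell\,(h')^2\big(1-(h')^2\big).
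\]
Let $e_\ell(s)=\exp(\sqrt{2\ell}\,s)$ for $\ell>0$, and $e_0(s)=s$. The Schwarzian derivative of $e_\ell$ is $-\ell$. By the chain rule, at points where $h'\ne0$ the inequality $\mathcal S_\ell h<0$ says that $e_\ell\circ h\circ e_\ell^{-1}$ has negative Schwarzian derivative. The inequality is not affected by adding a constant to $h$.

\begin{lemma}\label{lem:schwarz}
Let $h_c=h_{q_c,0}$. Then $h_c'(0)=h_c''(0)=0<h_c'''(0)$, and there is an $\ell\ge0$ such that $h_c'>0$ and $\mathcal S_\ell h_c<0$ outside $2\pi\Z$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $s=S_0(\theta)$ with $\theta\in[0,\pi]$. Put $w=p^2$, which increases strictly from $w(0)=1/3$. Since $\dd/\dd s=w\,\dd/\dd\theta$, equations \eqref{eq:mathieu} and \eqref{eq:h0} give
\[
h_c'=\tfrac32\big(w-\tfrac13\big),\qquad h_c''=3p^3p',\qquad h_c'''=9w^2(p')^2+3w^3U .
\]
This proves the statements about the derivatives. Substitution gives
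\[
\mathcal S_\ell h_c=-\tfrac92w^2\,(R_1+R_2),
\]
where
\[
R_1=(p')^2-\big(w-\tfrac13\big)U,\qquad
R_2=\big(w-\tfrac13\big)(1-w)\Big(U-\ell\,\frac{9-w^{-2}}8\Big).
\]
We have $R_1(0)=0$ and $R_1'=(w-\frac13)\,q_c\sin\theta$. Hence $R_1>0$ on $(0,\pi]$.

Since $\av{1/w}=1$, there is a $\theta_1\in(0,\pi)$ with $w(\theta_1)=1$. If $U(\theta_1)\ge0$, we take $\ell=U(\theta_1)$. The last factor of $R_2$ is then decreasing and vanishes at $\theta_1$. It has the sign of $1-w$, so $R_2\ge0$.

If $U(\theta_1)<0$, we take $\ell=0$. Where $U\ge0$ we have $w<1$ and $R_2\ge0$. Where $U<0$ we have $R_1+R_2=(p')^2-(w-\frac13)wU>0$.
\end{proof}

\begin{lemma}\label{lem:nbhd}
There is a $C^3$-neighbourhood $\mathcal U$ of $h_c$, among lifts of degree one, with the following property. If $h\in\mathcal U$ and $\min h'<0$, then $h$ has exactly two critical points modulo $2\pi$, both non-degenerate, and $\mathcal S_\ell h<0$ everywhere else.
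\end{lemma}

\begin{proof}
Let $b=h_c'''(0)$. Choose a small interval $L$ around $0$, and then $\mathcal U$, such that $0.9b\le h'''\le1.1b$ and $\ell|h'|\le0.1b$ on $L$, while $h'>0$ and $\mathcal S_\ell h<0$ outside $L+2\pi\Z$. Then $h'$ is strictly convex on $L$, which gives the critical points. On $L$ we have
\[
\mathcal S_\ell h\le h'(h'''+\ell h')-\tfrac32(h'')^2 .
\]
This is negative where $h'<0$. Where $h'>0$, integration from the minimum of $h'$ gives $(h'')^2\ge1.8b\,h'$, so that $\mathcal S_\ell h\le(1.2-2.7)b\,h'<0$.
\end{proof}

Let $h$ be as in Lemma \ref{lem:nbhd} and $F=\alpha+h$. In the coordinate $e_\ell$, every map $F^N-2\pi l$ with $N\ge1$ and $l\in\Z$ has negative Schwarzian derivative. It therefore obeys the \textit{minimum principle}: on a compact interval without critical points, the modulus of its derivative at an interior point exceeds the smaller of the two endpoint values \cite[Sec.~II.6]{dMvS}. Multipliers of fixed points are the same in both coordinates.

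\subsection{Misiurewicz Parameters}

\begin{proposition}\label{prop:pcf}
Given $\delta>0$, for each sufficiently small $\Omega>0$ there are $q_*\in(q_c-\delta,q_c+\delta)$ and $\alpha_*$ such that $h_{q_*,\Omega}$ satisfies the hypotheses of Lemma \ref{lem:nbhd}, and both critical values of $f=\alpha_*+h_{q_*,\Omega}\bmod2\pi$ lie on periodic orbits contained in $\{f'>0\}$.
\end{proposition}

\begin{proof}
We have $\min h_{q,0}'=(3p_q(0)^2-1)/2$. Fix $q_-<q_c<q_+$ close to $q_c$. By Lemma \ref{lem:mathieu} and Theorem \ref{thm:return}(c), for small $\Omega$ the maps $h_q=h_{q,\Omega}$ with $q\in[q_-,q_+]$ lie in $\mathcal U$, and $\min h_q'$ is positive at $q_-$ and negative at $q_+$. Let $q_0$ be its largest zero.

For $F=\alpha+h_q$ define the non-decreasing degree one maps
\[
F^+(s)=\max_{u\le s}F(u),\qquad F^-(s)=\min_{u\ge s}F(u).
\]
They are continuous in $(s,\alpha,q)$, and coincide for $q=q_0$. For $q>q_0$ there are points $d^-<c^+<c^-<d^+$, close to $0$, such that $c^+$ is the local maximum of $F$, $c^-$ is the local minimum, and $F(d^\pm)=F(c^\pm)$. Modulo $2\pi$, the map $F^+$ is constant on $[c^+,d^+]$, the map $F^-$ is constant on $[d^-,c^-]$, and each equals $F$ elsewhere. We write $\rot$ for the rotation number, measured in full turns.

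\textit{Step 1: distinct rotation numbers.} Let $q=q_+$. Choose a smooth lift $g$ of a circle diffeomorphism with $h_q^-\le g\le h_q^+$. It can be obtained by flattening $h_q$ on $(d^-,c^+]$ and $[c^-,d^+)$, and joining the two pieces by an increasing arc. Choose $\alpha_0$ such that $g_0=\alpha_0+g$ has irrational rotation number. By Denjoy's theorem $g_0$ is conjugate to a rotation. For $\alpha=\alpha_0$ we have $F^+\ge g_0$, with strict inequality on an interval which every $g_0$-orbit visits within a bounded time. Hence $(F^+)^j>g_0^j$ everywhere for some $j$, and $\rot F^+>\rot g_0\ge\rot F^-$. Fix rationals in lowest terms such that
\begin{equation}\label{eq:rot}
\rot F^-<l'/N'<l/N<\rot F^+\qquad\text{at }(\alpha_0,q_+).
\end{equation}

\textit{Step 2: choice of parameters.} For $q\in[q_0,q_+]$ define $\alpha^+(q)$ and $\alpha^-(q)$, respectively, as the values of $\alpha$ for which
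\[
\min_s\big((F^+)^N(s)-s-2\pi l\big)=0,\qquad\max_s\big((F^-)^{N'}(s)-s-2\pi l'\big)=0 .
\]
Both expressions are continuous, and increase in $\alpha$ with slope at least one. So $\alpha^\pm$ are well-defined and continuous. We have $\rot F^+=l/N$ at $\alpha^+$ and $\rot F^-=l'/N'$ at $\alpha^-$. Since $F^+=F^-$ at $q_0$, it follows that $\alpha^-(q_0)<\alpha^+(q_0)$. By \eqref{eq:rot}, $\alpha^+(q_+)<\alpha_0<\alpha^-(q_+)$. Hence $\alpha^+(q_*)=\alpha^-(q_*)=:\alpha_*$ for some $q_*\in(q_0,q_+)$. We fix these parameters.

\textit{Step 3: the critical values.} Let $O\subset\R$ be the lift of the periodic $F^+$-orbit through a point at which the above minimum is attained. It avoids $[c^+,d^+)$. Otherwise $(F^+)^N-2\pi l$ would be constant just to the right of a fixed point, although it lies above the identity. Thus $O$ is a periodic orbit of $F$ on which $F'>0$. We claim that $d^+\in O$.

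Suppose not, and put $\tilde F=F^N-2\pi l$. Near $O$ we then have $\tilde F=(F^+)^N-2\pi l\ge\mathrm{id}$, so $\tilde F'=1$ on $O$. Since $\rot F^-\ne l/N$, the set $O$ is not an orbit of $F^-$, and it must meet $(d^-,c^+)$. There are therefore consecutive points $s_0<s_3$ of $O$ with
\[
d^-<s_0<c^+<d^+<s_3 .
\]
Let $s_1\in(c^-,d^+)$ satisfy $F(s_1)=F(s_0)$. Modulo $2\pi$, the $N$ gaps of $O$ are permuted cyclically by $F^+$, and only $[s_0,s_3]$ contains critical points of $F$. Hence $\tilde F$ maps $[s_1,s_3]$ diffeomorphically onto $[s_0,s_3]$.

We have $\tilde F(s_1)<s_1$, and $\tilde F\ge\mathrm{id}$ near $s_3$. So there is a first fixed point $s_2\in(s_1,s_3)$, and $\tilde F'(s_2)\ge1$. By the minimum principle, the derivative of $\tilde F$ in the coordinate $e_\ell$ exceeds one between $s_2$ and $s_3$. This is impossible, because both points are fixed.

Thus $F(c^+)=F(d^+)\in O$. The argument for $c^-$ is the same after conjugating by $s\mapsto-s$.
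\end{proof}

\begin{proposition}\label{prop:mis}
The map $f$ of Proposition \ref{prop:pcf} is a Misiurewicz map, and $f_\alpha=\alpha+h_{q_*,\Omega}$ satisfies condition \textup{(iv)} of Theorem \ref{thm:WY}.
\end{proposition}

\begin{proof}
The orbits of the critical values form a finite set $\mathcal P$ disjoint from $\mathcal C$. So (M1) holds for small $\delta_0$, and no periodic orbit has multiplier zero.

We show that every periodic orbit is hyperbolic and repelling. Otherwise some $\tilde F=F^N-2\pi l$, with $N$ even, has a fixed point $s$ with multiplier in $(0,1]$. Consider the maximal interval around $s$ on which $\tilde F'>0$. By the minimum principle, the derivative in the coordinate $e_\ell$ is less than one on at least one side of $s$. The endpoint on that side converges strictly monotonically to $s$ under $\tilde F$. But this endpoint is a critical point of $\tilde F$, so its orbit on the circle is finite. This is a contradiction.

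Next, fix intervals around the critical points which are disjoint from $\mathcal P$. All inverse branches of $F^j$ are diffeomorphisms on lifts of these intervals. Their images have length less than $2\pi$, since they contain no critical point. The Koebe principle for maps with negative Schwarzian derivative \cite[Sec.~IV.1]{dMvS} bounds their distortion on the middle thirds of the intervals; note that $e_\ell$ has bounded distortion on intervals of length $2\pi$. Hence there is a $c_1>0$, independent of small $\delta_0$, such that
\[
|(f^j)'(s)|\ge c_1\qquad\text{whenever }f^j(s)\in V .
\]
Put $c_0=\min\{1,c_1/2\}$.

Let $s$ be at a small distance $\Delta$ from $c\in\mathcal C$. Then $f(s)$ is at a distance comparable to $\Delta^2$ from the repelling periodic point $f(c)$. Let $j$ be the first time at which $f^j(s)$ and $f^j(c)$ are a small fixed distance apart. Linearisation at the periodic orbit gives a constant $K$ such that
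\[
K^{-1}|\log\Delta|\le j\le K|\log\Delta|,\qquad|(f^j)'(s)|\ge(K\Delta)^{-1}.
\]
Fix $\delta_0$ so small that $(K\Delta)^{-1}\ge c_0^{-1}\Delta^{-1/3}$ for $\Delta\le\delta_0$. Then (M3) holds for every $\lambda_0\le1/K$.

Ma\~n\'e's theorem \cite[Sec.~III.5]{dMvS} states that a $C^2$ map whose periodic orbits are all hyperbolic and repelling is uniformly expanding outside any neighbourhood of its critical points. So there are $c_2,\lambda_2>0$ such that $|(f^j)'(s)|\ge c_2\me^{\lambda_2j}$ whenever $s,\dots,f^{j-1}(s)\notin V$. We use this bound for large $j$ and the bound $c_1$ for the other $j$. This gives (M2) for small $\lambda_0$.

Finally, $\frac{\dd}{\dd\alpha}f_\alpha(c(\alpha))=1$. The point $v(\alpha)$ is periodic, say of period $N$, and
\[
v'(\alpha_*)=-\frac{\sum_{i=1}^N(f^{N-i})'(f^i(v))}{(f^N)'(v)-1}<0,
\]
because $f'>0$ along its orbit. This proves (iv).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

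Fix a small $\Omega_*>0$, and let $q_*,\alpha_*$ be given by Proposition \ref{prop:pcf}. For $(q,\Omega)$ near $(q_*,\Omega_*)$ and large $n$, the quantity $\Omega\sigma_*a+\Phi_n$ covers an interval of length $20\sigma_*>2\pi+2$ as $a$ runs through $[0,20/\Omega]$. On a subinterval it therefore defines, modulo $2\pi$, a parameter $\alpha\in[\alpha_*-1,\alpha_*+1]$. We obtain a family $T_\alpha^{q,\Omega,n}$ of maps of $\cA$ into itself. They are embeddings, since they are induced by a flow between transverse sections. By Theorem \ref{thm:return}(a), the family converges in $C^3$ to $(\alpha+h_{q,\Omega}(s)+Z,0)$ as $n\to\infty$.

We claim that for all $(q,\Omega)$ in a neighbourhood of $(q_*,\Omega_*)$, the conclusion of Theorem \ref{thm:WY} holds for this family for all large $n$. If not, there are $(q_j,\Omega_j)\to(q_*,\Omega_*)$, for each of which it fails for arbitrarily large $n$. Choose such an $n_j$ so large that Theorem \ref{thm:return} applies with an error of at most $1/j$ in (a). By Theorem \ref{thm:return}(c) and (d), the sequence $T_\alpha^{q_j,\Omega_j,n_j}$ satisfies (i) and (ii) with $\mathcal F=\alpha+h_{q_*,\Omega_*}(s)+Z$. It satisfies (iii) and (iv) by Proposition \ref{prop:mis}. This contradicts Theorem \ref{thm:WY}. We let $\mathcal O$ be the union of these neighbourhoods over $\Omega_*\in(0,\Omega_0)$, intersected with $(q_c-\delta,q_c+\delta)\times(0,\Omega_0)$.

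Now fix parameters for which $T$ has the properties in Theorem \ref{thm:WY}. Almost every solution meets $\cA$, by Theorem \ref{thm:return}(b), and the solutions through a null subset of $\cA$ form a null set. Return times to $\cA$ are bounded above and below, and the flow is uniformly transverse to $\cA$. So a positive exponent for $T$ gives a positive exponent for the flow, which proves (a).

The flow modulo $M$ has return map $T$. Almost every orbit of this quotient flow is therefore generic for the suspension $\bar\nu_i$ of one of the ergodic SRB measures of $T$. The quotient map is a double covering. Hence the invariant probability measures which project to $\bar\nu_i$ are the convex combinations of one ergodic lift $\nu_i$ and of $M_*\nu_i$. They are absolutely continuous with respect to the symmetric lift of $\bar\nu_i$, so they are SRB measures. This proves (b). An asymptotically stable periodic solution would have an open basin on which (b) fails, which proves (c). \qed

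\section{Application to Subcritical Forcing}\label{sec:app}

Theorem \ref{thm:return} also shows that the constant $q_c$ in Theorem \ref{thm:main} marks the onset of strange attractors in this regime.

\begin{proposition}
Let $0<q<q_c$. For each sufficiently small $\Omega>0$, and then for all sufficiently large $\mu$, equation \eqref{eq:vdp} with $\omega=\Omega\mu$ and $B=q\Omega^3\mu^2$ has an invariant two-dimensional torus which attracts almost every solution.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:mathieu} and Theorem \ref{thm:return}(c), $h_{q,\Omega}'>0$ for small $\Omega$. Apply Theorem \ref{thm:return}(a) with $n=\mu^2$ and $a=0$. The second component of $T$ tends to zero in $C^1$. The first is bounded in $C^1$, and its $s$-derivative is bounded away from zero. For such maps the annulus principle \cite[Sec.~4.2]{SSTC} gives an invariant $C^1$ graph over the circle which attracts all of $\cA$. The orbits through this graph form the torus, and Theorem \ref{thm:return}(b) completes the proof.
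\end{proof}

\section{Summary and Outlook}\label{sec:summary}

We have shown that almost every solution of the forced van der Pol equation is chaotic, for a set of parameters of positive measure. The blow-up of the fold circle reduces the return map to the circle map \eqref{eq:h0}. In the limit $\mu\to\infty$ followed by $\omega/\mu\to0$, the attracting torus exists up to the amplitude $B\sim q_c\,\omega^3/\mu$, and chaotic parameters accumulate on this threshold.

Some questions remain. We have not shown that the SRB measure is unique or mixing. Our parameters satisfy $\omega\propto\mu$, so they do not include the scaling $\omega=O(1)$, $B\propto\mu$ of Cartwright and Littlewood. It would also be interesting to know how far above $q_c$ the equation can be free of stable periodic solutions.

\end{document}
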